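\documentclass[12pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\F{\mathbb{F}}
\def\E{\mathbb{E}}\def\Prob{\mathbb{P}}
\def\CC{\mathcal{C}}\def\Cc{\mathbf{C}}\def\OO{\mathcal{O}}\def\VV{\mathcal{V}}
\def\DD{\mathcal{D}}\def\UU{\mathcal{U}}\def\PP{\mathcal{P}}
\def\Ent{\mathbf{H}}\def\Inf{\mathbf{I}}\def\pp{\mathfrak{p}}\def\eps{\varepsilon}
\def\PSL{\mathrm{PSL}}\def\Cl{\mathrm{Cl}}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
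\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title[Sparse equidistribution of closed geodesics]{Sparse equidistribution of closed geodesics beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke neighbours of a closed geodesic indexed by a product of arbitrary sets $E_i\subset\mathbf{P}^1(\F_{p_i})$ of size $p_i^\delta$ equidistribute, provided there are enough primes $p_i$ with comparable logarithms. On the modular surface mass can escape, and we determine how much. It follows that on a compact Shimura curve every single closed geodesic of discriminant $df^2$ equidistributes as $f\to\infty$ along a set of density one, and that the period of the continued fraction of $f\sqrt d$ obeys the Gauss--Kuzmin law for almost all $f$. The latter was known under GRH. For typical smooth conductors we prove the sparse equidistribution conjectures of Michel--Venkatesh and Nordentoft for orbits of any polynomial size, up to the escape of mass. We also treat very small collections of arbitrary discriminant.
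\end{abstract}
\maketitle

\section{Introduction}
By Duke's theorem \cite{Du}, the closed geodesics of discriminant $D$ on the modular surface equidistribute as $D\to\infty$. Their total length is $D^{1/2+o(1)}$. The sparse equidistribution conjecture of Michel and Venkatesh \cite[Conj.\ 1]{MV}, stated by them for Heegner points (see also \cite{ELMV09}), predicts the same behaviour for the orbit of a subgroup of the class group as soon as its total length exceeds $D^\delta$. Subconvexity gives this when $\delta$ is close to $1/2$ \cite{HM}, \cite{Po}, and recent work of Humphries--Yang \cite{HY} reaches $\delta>\frac12-\frac1{128}$. The ergodic method \cite{ELMV12} needs $\delta=\frac12-o(1)$. Even the Lindel\"of hypothesis stops at $\delta>1/4$, the square root of the size of the packet. The same limits apply to the surfaces bounded by closed geodesics introduced by Duke--Imamo\={g}lu--T\'oth \cite{DIT}, and to the partial coverings of Nordentoft--Tan \cite{NT}, who showed that these equidistribute whenever the geodesics do.

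In this paper we give a method which passes the square-root barrier and uses no bounds for $L$-functions. Our main result (Theorem \ref{thm:intro}) is an analogue for Hecke correspondences of the multilinear exponential sum estimates of Bourgain--Glibichuk--Konyagin \cite{BGK} and Bourgain \cite{Bo}. It gives the whole range $\delta>0$ for typical smooth conductors. It also applies to \emph{individual} closed geodesics of almost every conductor, although these are only known to have length at least $D^{1/4-o(1)}$.

\subsection{Statement of results}
Let $\OO$ be a maximal order in an indefinite quaternion algebra $B\subset M_2(\R)$ over $\Q$, with $\OO=M_2(\Z)$ if $B$ is split. Let $\Gamma\le G=\PSL_2(\R)$ be the image of its norm one units. Then $X=\Gamma\backslash G$ is the unit tangent bundle of the modular surface or of a compact Shimura curve. We write $\mu_X$ for its Haar probability measure and $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$ for the geodesic flow. The length measure of a geodesic $\CC$ is $\mu_\CC$, and $\mu_\Cc=\sum_{\CC\in\Cc}\mu_\CC$ for a collection $\Cc$, counted with multiplicity.

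\begin{defi}
Collections $\Cc_n$ of closed geodesics \emph{equidistribute} if $\mu_{\Cc_n}/\mu_{\Cc_n}(X)\to\mu_X$ weakly. They \emph{equidistribute in ratio} if
$$\mu_{\Cc_n}(\phi)/\mu_{\Cc_n}(\psi)\to\mu_X(\phi)/\mu_X(\psi)$$
for all $\phi,\psi\in C_c(X)$ with $\psi\geq0$, $\psi\ne0$.
\end{defi}
The two notions agree when $X$ is compact. On the modular surface the second allows mass to escape, but it still determines the statistics of continued fractions.

For a prime $p$ unramified in $B$, the left ideals of $\OO$ of reduced norm $p$ are indexed by $\mathbf P^1(\F_p)$. Given distinct such primes $p_1,\dots,p_k$ and $e\in\prod_i\mathbf P^1(\F_{p_i})$, let $\alpha_e$ be a generator of positive norm of the intersection of the corresponding ideals. A closed geodesic $\CC:t\mapsto\Gamma ga_t$ has the Hecke neighbours $\CC_e:t\mapsto\Gamma\alpha_ega_t$. We traverse $\CC$ and all the $\CC_e$ for a common period.

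\begin{thm}\label{thm:intro}
Let $\delta,\eps>0$ and $\phi\in C_c(X)$. The following holds for all sufficiently large $k$ and all $N$ sufficiently large in terms of $k$. Let $p_1,\dots,p_k\in[N,N^2]$ be distinct primes, let $E_i\subset\mathbf P^1(\F_{p_i})$ be any sets with $|E_i|\ge N^\delta$, and let $\CC$ be any closed geodesic. Then
$$\Big|\frac1{|E_1|\cdots|E_k|}\sum_{e\in E_1\times\dots\times E_k}\mu_{\CC_e}(\phi)-W\mu_X(\phi)\Big|\le\eps W.$$
Here $W$ is the whole period if $X$ is compact, and otherwise the time that $\CC$ spends at height at most $p_1\cdots p_k$.
\end{thm}
Theorem \ref{thm:main} below also lets the prime vary within each $E_i$.

\subsubsection{Applications}
Fix a positive non-square discriminant $d$. The first application involves no averaging over classes.

\begin{cor}\label{cor:single}
There is a set $\mathcal N$ of integers of natural density one with the following property. For $f\in\mathcal N$ let $\CC_f$ be any closed geodesic of discriminant $df^2$ on $X$, whenever one exists. Then $\CC_f$ equidistributes in ratio as $f\to\infty$ in $\mathcal N$.

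Moreover, if $x_f$ is any quadratic irrational of discriminant $df^2$, then the frequency of each finite word in the period of the continued fraction of $x_f$ tends to its Gauss--Kuzmin probability as $f\to\infty$ in $\mathcal N$.
\end{cor}
For example, for almost all $f$ the proportion of the digit $j$ in the period of $f\sqrt2$ is $\log_2(1+\frac1{j(j+2)})+o(1)$. Aka--Shapira \cite{AS} proved this for $f$ composed of a fixed finite set of primes, and noted that it fails along some sequences. Aka \cite{Ak} proved it for almost all $f$, with a rate, assuming GRH. Aka--Gonen Cohen \cite{AG} study Hecke neighbours under a positive entropy assumption, which excludes closed geodesics.

Next we turn to subgroups. We call a sequence of integers $f\to\infty$ \emph{smooth} if each $f$ is square-free and its largest prime factor is $f^{o(1)}$. Put $\Lambda_d(f)=\lcm_{p\mid f}(p-(\frac dp))$ and $\Lambda(f)=\lcm_{p\mid f}(p-1)$. Both are $f^{1-o(1)}$ for almost all $f$ \cite{KR}, \cite{EPS}, and for such $f$ the size conditions below read $f^{\delta+o(1)}$.

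\begin{cor}\label{cor:smooth}
Fix $\delta>0$ and let $f$ run through a smooth sequence. Let $\CC$ be a closed geodesic of discriminant $df^2$ and length $|\CC|$, and let $H\le\Cl^+(df^2)$ be a subgroup with $|H||\CC|\ge f^{1+\delta}/\Lambda_d(f)$. Then the orbits $H\CC$ equidistribute in ratio. If $\delta>1/2$, they equidistribute.
\end{cor}

For $a\in(\Z/q)^\times$ let $\CC_a$ be the closed geodesic on the modular surface attached to $\begin{psmallmatrix}a&*\\q&\bar a\end{psmallmatrix}\in\PSL_2(\Z)$, where $0<a<q$ and $1<\bar a\le q+1$.

\begin{cor}\label{cor:q}
Fix $\delta>0$ and let $q$ run through a smooth sequence. Let $cH$ be a coset of a subgroup $H\le(\Z/q)^\times$ with $|H|\ge q^{1+\delta}/\Lambda(q)$. Then the collections $\{\CC_a:a\in cH\}$ equidistribute in ratio. If $\delta>1/2$, they equidistribute.
\end{cor}
\begin{remark}
Nordentoft \cite{No} proved equidistribution for all $q$ when $|H|\ge q^{7/8+\eps}$. He observed that the Lindel\"of hypothesis gives $q^{1/2+\eps}$, and conjectured that $q^\delta$ suffices. Below the exponent $1/2$ the passage to ratios is necessary. Indeed, take $q=q_1q_2$ with $q_1=q^\delta$ and $H=\{a\equiv1\bmod q_2\}$. Then $a/q=j/q_1+1/q$, and for $j\ne0$ the geodesic $\CC_a$ spends a proportion at least $1-2\delta-o(1)$ of its length in one excursion to the cusp.
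\end{remark}

For arbitrary discriminants, including fundamental ones, we obtain a local form of Duke's theorem around any given class.

\begin{cor}\label{cor:local}
Fix $\delta>0$ and $m\ge1$. Let $\CC$ be any closed geodesic of discriminant $D$. Let $\PP_1,\dots,\PP_k$ be disjoint sets of prime ideals of the order of discriminant $D$, lying over distinct split primes in $[N,N^2]$, with $|\PP_i|\ge\max(N^\delta,(\log D)^2)$. If $k\to\infty$ and $N=D^{o(1)}$, then the collections $\{(\pp_1\cdots\pp_k)^m\CC:\pp_i\in\PP_i\}$ equidistribute in ratio.
\end{cor}
Here $k$ may grow arbitrarily slowly. Given enough small split primes, these collections have only $(\log D)^{O(k)}$ members.

\begin{cor}\label{cor:powers}
Fix $m\ge1$ and $\theta_0<1$. Let $D\to\infty$ through fundamental discriminants for which $L(s,\chi_D)\ne0$ in $\operatorname{Re}s>\theta_0$. Then every sequence of orbits of the subgroups of $m$-th powers $\Cl^+(D)^m$ equidistributes.
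\end{cor}
The hypothesis has been announced for all $D$, with $\theta_0=7/8$, in the preprint \cite{OAI}. No other result of this paper uses it. The case $m=2$ is that of genera. For $m\ge3$, the bound $D^{1/2-1/(2m)+\eps}$ for the index which follows from GRH \cite{EV} lies outside the range of the Lindel\"of hypothesis.

\begin{remark}
Whenever the conclusion above is equidistribution, \cite[Thm.\ 1.1]{NT} shows that the associated partial coverings cover the surface evenly. On a compact Shimura curve this applies to the covering of a single geodesic as in Corollary \ref{cor:single}. For typical smooth $q$ it raises the index allowed in \cite[Cor.\ 1.8]{NT} from $q^{1/8-\eps}$ to $q^{1/2-\eps}$. Through \cite[Sec.\ 7.2]{NT}, Corollary \ref{cor:powers} extends \cite[Thm.\ 2]{DIT} from genera to cosets of $m$-th powers.
\end{remark}
\begin{remark}
We do not treat prime conductors, or general subgroups for fundamental discriminants, and we obtain no rates. In Corollary \ref{cor:single} we do not exclude escape of mass on the modular surface.
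\end{remark}

\subsection{Idea of proof}
Choose $e$ at random and resample its coordinates one at a time. This gives a chain of points of $X$, all with the law that we want to understand, in which consecutive points are related by rational matrices of height $N^{O(1)}$. A pigeonhole argument on entropy, related to the entropy decrement of Tao \cite{Ta}, finds a block of steps whose product is almost independent of the positions of its endpoints at a small scale $r$. So the law is roughly invariant under a random element of $G$ that does not depend on the point.

This random element does not concentrate near proper subgroups (Section \ref{sec:escape}). As in Bourgain--Lindenstrauss \cite{BL}, rational matrices very close to a subgroup lie in one, so they preserve a rational line in the Lie algebra. Most Hecke steps raise the height of that line, and a matrix of small height cannot preserve a line of large height.

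The flattening method of Bourgain--Gamburd \cite{BG} now shows that the law has almost full dimension at scale $r$ (Section \ref{sec:dim}). As in Linnik's method \cite{ELMV12}, a large deviation bound for the geodesic flow turns this into equidistribution (Section \ref{sec:equi}).

\section{Background}
We identify $G$ with $\mathrm{GL}_2^+(\R)/\R^\times$ and fix a left-invariant Riemannian metric on it. The $\rho$-neighbourhood of a set $A$ is $A^{(\rho)}$, and $B_\rho$ is the $\rho$-ball about the identity. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, applied to elements of $G$ through their lifts to $\mathrm{SL}_2(\R)$. Implied constants may depend on $\OO$, $k$ and the other fixed parameters, and $N$ is large in terms of all of them. For quaternion orders we refer to \cite{Vo}.

\subsection{Heights and Hecke neighbours}
Let $\VV$ be the set of primitive vectors in the lattice of trace zero elements of $\OO$, and put $\|\beta\|_g=\|g^{-1}\beta g\|$. If $B$ is a division algebra we set $\hgt(g)=1$. If $B$ is split, the nilpotent $\beta\in\VV$ correspond, up to signs, to the primitive row vectors $v\in\Z^2$, with $\|\beta\|_g=|vg|^2$. In this case we set
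$$\hgt(g)=\max_{\gamma\in\Gamma}\operatorname{Im}(\gamma gi)=\max\{\|\beta\|_g^{-1}:\beta\in\VV\text{ nilpotent}\}\ge\sqrt3/2.$$
Two non-proportional nilpotent elements satisfy $\|\beta_1\|_g\|\beta_2\|_g\ge1$. A non-nilpotent $\beta\in\VV$ has $|\nrd\beta|\geq1$, so in all cases
\begin{equation}\label{eq:lower}\|\beta\|_g\ge1/\hgt(g)\qquad(\beta\in\VV).\end{equation}
Fix a Borel fundamental domain $\DD\subset G$ for $\Gamma$ on which $\|x\|^2\ll\hgt(x)$. We call $x$ \emph{low} if $\hgt(x)\le2N^2$.

Let $p$ be an odd prime unramified in $B$, and identify $\OO\otimes\Z_p$ with $M_2(\Z_p)$. A \emph{neighbour at $p$} is a left ideal $J\subset\OO$, not contained in $p\OO$, of reduced norm $n(J)=p^m>1$. It has a generator $\alpha$ of norm $n(J)$, and its \emph{direction} is the line $\ker(\alpha\bmod p)\in\mathbf P^1(\F_p)$. We say that $J$ is \emph{special} for $\beta\in\VV$ if its direction is an eigenline of $\beta\bmod p$. As $\beta\bmod p$ is not scalar, at most two neighbours of norm $p$ are special for $\beta$.

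Let $e=(J_i)$ be a tuple of neighbours at distinct primes, and let $g\in G$. The ideal $\bigcap J_i$ has a generator $\alpha_e$ of norm $n(e)=\prod n(J_i)$, unique up to norm one units on the left. We normalize it so that $x_e:=\alpha_eg$ lies in $\DD$.

\begin{lemma}\label{lem:hecke}
\begin{enumerate}[(i)]
\item Let $\beta\in\VV$, and let $\beta_e\in\VV$ be the positive multiple of $\alpha_e\beta\alpha_e^{-1}$. Then $\|\beta_e\|_{x_e}=\|\beta\|_g\prod_iD_i$, where $D_i\in[n(J_i)^{-1},n(J_i)]$ depends only on $J_i$ and $\beta$. If $J_i$ is not special for $\beta$, then $D_i=n(J_i)$.
\item Let $e^+$ be obtained from $e$ by adjoining a neighbour $J$ of norm $n$ at a new prime. Then $n^{-1}\le\hgt(x_{e^+})/\hgt(x_e)\le n$. Moreover
$$\hgt(x_{e^+})\le\max(\hgt(x_e)/n,\,2n),$$
unless $J$ is special for a certain $\beta\in\VV$ which depends only on $g,e$ and satisfies $\|\beta\|_g\le2n(e)$.
\item Suppose that $e,e'$ differ in at most $s$ coordinates, all of norm at most $N^2$, and that $x_e,x_{e'}$ are low. Then $x_ex_{e'}^{-1}$ is represented by some $\lambda\in\OO$ with $0<\nrd\lambda\le N^{4s}$ and $\|\lambda\|\ll N^{2s+2}$. It is scalar only if $\OO\alpha_e=\OO\alpha_{e'}$.
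\end{enumerate}
\end{lemma}
\begin{proof}
(i) The factor making $\alpha_e\beta\alpha_e^{-1}$ primitive can be computed one prime at a time, and it is trivial where $\alpha_e$ is a unit. At the prime of $J_i$ we may change bases so that $\alpha_e=\mathrm{diag}(1,p^m)$. Conjugation sends $\begin{psmallmatrix}a&b\\c&-a\end{psmallmatrix}$ to $\begin{psmallmatrix}a&bp^{-m}\\cp^m&-a\end{psmallmatrix}$, and $J_i$ is special exactly when $p\mid b$.

(ii) We may assume that $B$ is split. The first claim follows from (i). Choose $\beta$ nilpotent with $\|\beta_e\|_{x_e}=1/\hgt(x_e)$. Then $\|\beta\|_g\le2n(e)$ by (i). If $J$ is not special, adjoining it multiplies the norm of $\beta_e$ by $n$. Every nilpotent element not proportional to $\beta_e$ has norm at least $\hgt(x_e)\geq1/2$ at $x_e$, and so gives norm at least $1/(2n)$ at $x_{e^+}$.

(iii) Write $\alpha_e=\alpha\alpha_*$ and $\alpha_{e'}=\alpha'\alpha_*$ with $\alpha,\alpha'\in\OO$, where $\alpha_*$ belongs to the common coordinates, and take $\lambda=\alpha\overline{\alpha'}$. Then $\|\lambda\|=(\nrd\lambda)^{1/2}\|x_ex_{e'}^{-1}\|$. The last claim holds because $\alpha_e$ and $\alpha_{e'}$ are primitive in $\OO$.
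\end{proof}

\begin{defi}
Let $E_1,\dots,E_k$ be finite sets of neighbours with norms in $[N,N^2]$, such that no prime occurs in two of the sets. They are \emph{$(\delta,N)$-admissible at $g$} if for each $i$ we have $|E_i|\ge N^\delta$, and for each $\beta\in\VV$ with $\|\beta\|_g\le N^{10k}$ at most $N^{-\delta}|E_i|$ elements of $E_i$ are special for $\beta$.
\end{defi}
If each $E_i$ consists of at least $2N^\delta$ neighbours of a single prime norm $p_i$, then the sets are admissible at every $g$.

\subsection{Flattening}
Put $P_r=\mathbf 1_{B_r}/\vol(B_r)$. We use the flattening lemma of Benoist--de Saxc\'e \cite{BdS}, in the form proved for non-compact groups by Boutonnet--Ioana--Salehi Golsefidy.

\begin{thm}[{\cite[Lem.\ A.1]{BISG}}]\label{thm:flat}
Given $\sigma,\kappa>0$ there is $\epsilon>0$ such that the following holds for all small $r$. Let $\nu$ be a symmetric probability measure on $G$ supported in $B_\epsilon$, with $\|\nu*P_r\|_2\ge r^{-\sigma}$. Suppose that $(\nu*\nu)(L^{(\rho)})\le r^{-\epsilon}\rho^\kappa$ for all $\rho\ge r$ and all proper closed connected subgroups $L<G$. Then $\|\nu*\nu*P_r\|_2\le r^\epsilon\|\nu*P_r\|_2$.
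\end{thm}

\begin{cor}\label{cor:flat}
Given $\sigma,\kappa>0$ there are $n\ge1$ and $\theta\in(0,1/2)$ such that the following holds for all small $r$. Let $\mu$ be a probability measure on $B_\theta$ with
\begin{equation}\label{eq:nonconc}\mu(hL^{(\rho)})\le r^{-\theta}\rho^\kappa\end{equation}
for all $h\in G$, $\rho\ge r$ and $L$ as above. Let $\nu$ be the law of $g_2^{-1}g_1$, where $g_1,g_2$ are independent with law $\mu$. Then $\nu^{*n}(A)\le r^{-\sigma}\vol(A^{(r)})^{1/2}$ for every Borel set $A\subset G$.
\end{cor}
\begin{proof}
Condition \eqref{eq:nonconc} passes to all convolution powers of $\nu$. We have $\|\nu*P_r\|_2\ll r^{-3/2}$, and convolution does not increase norms. Take $n=2^{\lceil2/\epsilon\rceil}$ and $\theta<\min(\epsilon,1)/(2n)$. Repeated use of Theorem \ref{thm:flat} gives $\|\nu^{*n}*P_r\|_2\le r^{-\sigma}$. Now apply Cauchy--Schwarz to $\nu^{*n}(A)\le\int_{A^{(r)}}\nu^{*n}*P_r$.
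\end{proof}

\subsection{Large deviations}
Write $A_T\phi(x)=\frac1T\int_0^T\phi(xa_t)\,dt$. The next bound is well known. We include a proof by the usual argument for walks on expanders.

\begin{lemma}\label{lem:ld}
Let $\phi:X\to[-1,1]$ be Lipschitz and $\eps>0$. There is $c>0$ such that $\mu_X\{|A_T\phi-\mu_X(\phi)|>\eps\}\le e^{-cT}$ for all large $T$.
\end{lemma}
\begin{proof}
Let $\pi$ be the representation of $G$ on $L^2(X)$, let $\psi$ be a smooth probability density supported near the identity, and let $\tau$ be large. Take $x_0$ with law $\mu_X$ and put $x_j=x_{j-1}g_ja_\tau$ for $1\le j\le n=\lfloor T/\tau\rfloor$, with $g_j$ independent of density $\psi$. The transition operator is $P=\pi(\psi)\pi(a_\tau)$. Put
$$S=\{x:|A_\tau\phi(xa_{-\tau})-\mu_X(\phi)|>\eps/4\}.$$
As $\tau\to\infty$ we have $\mu_X(S)\to0$ by ergodicity, and the norm of $\pi(\psi)\pi(a_\tau)\pi(\psi)$ on $L^2_0(X)$ tends to $0$ by exponential mixing. Hence $\zeta:=\sup_{l\ge2}\|\mathbf 1_SP^l\mathbf 1_S\|\to0$. Any set of indices has a subset of at least half its size with no two consecutive members. So the probability that more than $\eps n/8$ of the $x_j$ lie in $S$ is at most $2^n\zeta^{\eps n/16-1}$. This is at most $2^{-n}$ once $\tau$ and $n$ are large.

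Let $u(\cdot)$ and $u^-(\cdot)$ be the upper and lower unipotent subgroups. Put $\xi_n=0$ and write recursively $g_ju^-(e^{-\tau}\xi_j)=u^-(\xi_{j-1})b_j$ with $b_j$ upper triangular. All these factors stay near the identity. The points $y_j=x_ju^-(\xi_j)$ satisfy $y_j=y_{j-1}b_ja_\tau$, and $y_0$ has law $\mu_X$. Thus $y_j=y_0a_{t_j}u(O(e^{-\tau}))$ with $t_j-t_{j-1}=\tau+O(1)$. It follows that $x_ja_{-t}$ is within $O(e^{-t}+e^{t-\tau})$ of $y_0a_{t_j-t}$ for $0\le t\le\tau$. Therefore
$$A_T\phi(y_0)=\frac1n\sum_{j=1}^nA_\tau\phi(x_ja_{-\tau})+O(\tau^{-1}+n^{-1}),$$
which is within $\eps$ of $\mu_X(\phi)$ outside an event of probability $2^{-n}$.
\end{proof}

\section{Escape from subgroups}\label{sec:escape}
Let $E_1,\dots,E_k$ be $(\delta,N)$-admissible at $g$. Let $I$ be a set of $s\ge100$ indices, and fix a tuple $e_*\in\prod_{i\notin I}E_i$ with $x_{e_*}$ low. For $u\in E_I:=\prod_{i\in I}E_i$ we shorten the subscript $(e_*,u)$ to $u$.

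\begin{prop}\label{prop:escape}
Let $z\in G$, and let $L<G$ be a proper closed connected subgroup. Let $S\subset E_I$ be such that $x_u$ is low for $u\in S$, and $z^{-1}x_ux_v^{-1}z$ lies in $B_1$ and within $O(N^{-9s})$ of $L$ for all $u,v\in S$. Then
$$|S|\ll N^{-\delta\lfloor s/10\rfloor}|E_I|.$$
\end{prop}
\begin{proof}
We may assume $|S|\ge2$. We first show that there are $\beta,\beta'\in\VV$ with
\begin{equation}\label{eq:line}\|\beta\|_g\le N^{10k}\qquad\text{and}\qquad\beta_u=\beta'\quad\text{for all }u\in S.\end{equation}
Fix $v\in S$. Represent $x_ux_v^{-1}$ by $\lambda_u\in\OO$ as in Lemma \ref{lem:hecke}(iii), and put $\lambda_u^0=\lambda_u-\overline{\lambda_u}$. The group $L$ lies in a Borel subgroup or in a conjugate of $\mathrm{PSO}_2$. Let $\mathfrak l$ be the Lie algebra of this larger group. It contains the traceless parts of the elements of $L$, so
$$z^{-1}\lambda_u^0z=(\nrd\lambda_u)^{1/2}\big(Y_u+O(N^{-9s})\big)$$
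with $Y_u\in\mathfrak l$ bounded. The identities $\det[Y,Y']=0$ and $\tr([Y,Y']Y'')=0$ hold on $\mathfrak l$. Hence the integers $\nrd[\lambda^0_u,\lambda^0_{u'}]$ and $\tr([\lambda^0_u,\lambda^0_{u'}]\lambda^0_{u''})$ are $O(N^{8s-9s})$, and so they vanish.

If all the $\lambda_u^0$ commute, they are multiples of one $\beta'\in\VV$. Otherwise some commutator is a non-zero multiple of a nilpotent $\beta'\in\VV$. Every $\lambda_u^0$ is then orthogonal to $\beta'$ for the trace form, so $\lambda_u$ preserves $\ker\beta'$. In both cases $\lambda_u\beta'\lambda_u^{-1}$ is a positive multiple of $\beta'$ for all $u\in S$, and $\|\beta'\|\ll N^{4s+4}$. Define $\beta\in\VV$ by $\beta_v=\beta'$. Lemma \ref{lem:hecke}(i) gives $\|\beta\|_g\le N^{2k}\|\beta'\|_{x_v}\ll N^{6k+6}$. This proves \eqref{eq:line}.

If every $u\in S$ has more than $s/6$ coordinates special for $\beta$, then admissibility gives $|S|\le2^sN^{-\delta s/6}|E_I|$, and we are done. So suppose that some $u\in S$ has at most $s/6$ special coordinates. By Lemma \ref{lem:hecke}(i) and \eqref{eq:lower},
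$$\|\beta'\|_{x_u}\ge\|\beta_{e_*}\|_{x_{e_*}}N^{5s/6}N^{-2s/6}\gg N^{s/2-2},\qquad\text{whence}\quad\|\beta'\|\gg N^{s/2-4}.$$

Fix a subset $I_1\subset I$ of size $\lfloor s/10\rfloor$. Suppose that two distinct elements of $S$ agree outside $I_1$. By Lemma \ref{lem:hecke}(iii) and \eqref{eq:line}, there is a non-scalar $\lambda\in\OO$ with $\|\lambda\|\ll N^{s/5+2}$ which conjugates $\beta'$ to a positive multiple of itself. If $\beta'$ is not nilpotent, then $\lambda$ commutes with $\beta'$, so $\lambda-\overline\lambda$ is a non-zero integer multiple of $\beta'$. If $\beta'$ is nilpotent, its kernel is a rational eigenline of $\lambda$, spanned by an integer vector of length $O(\|\lambda\|)$. Either way $\|\beta'\|\ll\|\lambda\|^2\ll N^{2s/5+4}$, which contradicts the lower bound since $s\ge100$. Hence $|S|\le|E_I|/\prod_{i\in I_1}|E_i|$.
\end{proof}

\section{Dimension at a small scale}\label{sec:dim}
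We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information.

\begin{prop}\label{prop:dim}
For $\delta,\eta\in(0,1)$ there is $k_0$ such that the following holds for $k\ge k_0$ and $N$ large. Let $g\in G$ and $e^\sharp\in\prod_{i>k_0}E_i$ be random. Assume that almost surely $E_1,\dots,E_k$ are $(\delta,N)$-admissible at $g$ and $x_{e^\sharp}$ is low. Complete $e^\sharp$ to $e$ by choosing $e_i\in E_i$ uniformly and independently for $i\le k_0$. Then there is an integer $1\le s\le k_0$ such that, with $r=N^{-s}$, every Borel set $Z\subset X$ with $\mu_X(Z^{(r)})\le r^\eta$ satisfies
$$\Prob(\Gamma x_e\in Z)\le\eta.$$
\end{prop}
\begin{proof}
Let $n,\theta$ be given by Corollary \ref{cor:flat} for $\sigma=\eta/8$ and $\kappa=\delta/90$. Put
$$K=\lceil2000n/\eta^3\rceil,\qquad s_0=\lceil10K+16/\theta\rceil,\qquad k_0=s_0K^{17K}.$$

\emph{Step 1: resampling.} For $i\le k_0$ let $e_i'$ be an independent copy of $e_i$. For $0\le j\le k_0$ let $x_j\in\DD$ be the point attached to $(e_1',\dots,e_j',e_{j+1},\dots,e_k)$. Each $x_j$ has the law of $x_e$.

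Consider all tuples obtained from $e^\sharp$ by adjoining, for each $i\le k_0$, either $e_i$ or $e_i'$ or nothing. Let $\mathcal A$ be the event that all the resulting points are low. By Lemma \ref{lem:hecke}(ii) and admissibility, $\Prob(\mathcal A)=1-O(N^{-\delta})$. We condition on $\mathcal A$ from now on. By Lemma \ref{lem:hecke}(iii), each step $x_jx_{j-1}^{-1}$ takes $O(N^{16})$ values.

\emph{Step 2: choice of a block.} For $0\le l\le17K$, cut the $k_0$ steps into consecutive blocks of length $s_0K^l$. Regard each block as a random sequence of steps, and let $R_lk_0\log N$ be the sum of their entropies. Then $17\ge R_0\ge R_1\ge\dots\ge0$, so $R_l-R_{l+1}\le1/K$ for some $l$. Put
$$s=s_0K^l,\qquad r=N^{-s},\qquad T=\log(1/r).$$
By averaging, there are $K$ consecutive blocks $F_1,\dots,F_K$ of length $s$ with
\begin{equation}\label{eq:tc}\sum_i\Ent(F_i)-\Ent(F_1,\dots,F_K)\le T.\end{equation}

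Partition $G$ into the Voronoi cells of a maximal $r/2$-separated set. They have diameter at most $r$, and each $r$-ball meets $O(1)$ of them. Let $M_0,\dots,M_K$ be the cells containing the successive endpoints of the blocks $F_i$. The low points of $\DD$ lie in a ball of volume $O(N^2)$, so $\Ent(M_i)\le4T$. Given $M_0$ and $F_{<i}$, there are $O(1)$ possibilities for $M_{i-1}$. Hence
$$\Inf(F_i;M_{i-1})\le\Inf(F_i;F_{<i})+\Inf(F_i;M_0\mid F_{<i})+O(1).$$
By \eqref{eq:tc} and the chain rule, the sum over $i$ is at most $5T+O(1)$. Reading the blocks backwards gives the same bound for $\sum_i\Inf(F_i;M_i)$.

We can therefore choose one block, running from $y=x_a$ to $y'=x_{a+s}$, such that $\gamma=y'y^{-1}$ and the cells $M\ni y$, $M'\ni y'$ satisfy
$$\Inf(\gamma;M)+\Inf(\gamma;M')\le11T/K.$$
Suppose that some $Z$ violates the proposition for this $s$. Then $\Prob(\Gamma y\in Z)\ge\eta/2$.

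\emph{Step 3: localization.} Take a second Voronoi partition, with cells of diameter at most $\theta/2$, and let $\UU\ni y$ and $\UU'\ni y'$ be its cells. The pair $(\UU,\UU')$ takes $O(N^4)$ values. Conditioning on it therefore raises the sum of the two informations to at most $11T/K+10\log N\le12T/K$ on average.

The values of the pair for which $\Prob(\Gamma y\in Z\mid\UU,\UU')\ge\eta/4$ have total probability at least $\eta/4$. By Markov's inequality we can fix one of them, of probability at least $N^{-5}$, such that after conditioning on it
\begin{equation}\label{eq:local}\Prob(\Gamma y\in Z)\ge\frac\eta4,\qquad\Inf(\gamma;M)+\Inf(\gamma;M')\le\frac{96T}{\eta K}.\end{equation}
Fix $z\in\UU$ and $z'\in\UU'$. Let $\mu$ be the conditional law of $\tilde\gamma=z'^{-1}\gamma z$. It is supported in $B_\theta$.

\emph{Step 4: non-concentration.} We check \eqref{eq:nonconc}. We may assume $\rho\le1$. Put $s'=\lfloor\log(1/\rho)/(9\log N)\rfloor\le s$. If $s'<100$, then $N^{10}\rho^\kappa\ge1$. Otherwise let $I$ consist of the last $s'$ indices of the block.

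Return to the original probability space and fix all variables except $u=(e_i')_{i\in I}$. This fixes $y$, and $y'$ is the point $x_u$ of Section \ref{sec:escape}. Let $S$ be the set of $u$ for which $\mathcal A$ holds, $y\in\UU$, $y'\in\UU'$ and $\tilde\gamma\in hL^{(\rho)}$. If $S$ is non-empty, then $x_{e_*}$ is low by the definition of $\mathcal A$. For $u,v\in S$ the element $z'^{-1}x_ux_v^{-1}z'=\tilde\gamma_u\tilde\gamma_v^{-1}$ lies in $B_1$ and within $O(\rho)$ of $hLh^{-1}$. Proposition \ref{prop:escape} gives $|S|/|E_I|\ll N^{-\delta\lfloor s'/10\rfloor}\le N\rho^\kappa$.

We conditioned on an event of probability $\gg N^{-5}$. So in both cases $\mu(hL^{(\rho)})\ll N^{15}\rho^\kappa$, and \eqref{eq:nonconc} follows because $s\theta\ge16$.

\emph{Step 5: walking back and forth.} Using the conditional law from Step 3, construct a chain
$$V_0,\ \gamma_1,\ V_1,\ \gamma_2,\ V_2,\ \dots,\ \gamma_{2n},\ V_{2n}$$
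in which $(\gamma_j,V_j)$ depends on the past only through $V_{j-1}$, and all the triples $(V_{2j-2},\gamma_{2j-1},V_{2j-1})$ and $(V_{2j},\gamma_{2j},V_{2j-1})$ have the law of $(M,\gamma,M')$. Let $\Pi$ be the law of $(V_0,\gamma_1,\dots,\gamma_{2n})$, and let $\Pi_0$ be the product of its marginals. By the chain rule, data processing and \eqref{eq:local}, their relative entropy satisfies
\begin{equation}\label{eq:kl}
\mathrm D(\Pi\,\|\,\Pi_0)=\sum_j\Inf(\gamma_j;V_0,\gamma_{<j})\le\sum_j\Inf(\gamma_j;V_{j-1})\le\frac{96nT}{\eta K}\le\frac{\eta^2T}{20}.
\end{equation}

Let $Z_1=\{x\in\UU:\Gamma x\in Z\}$. Choose $y_0\in V_0\cap\UU$ as a function of $V_0$, and put $w=\gamma_{2n}^{-1}\gamma_{2n-1}\cdots\gamma_2^{-1}\gamma_1$. Let $\mathcal B$ be the event that $wy_0$ is within $(2n+1)r$ of $Z_1$. Left translations are isometries, so under the chain $wy_0$ is within $2nr$ of $V_{2n}$. The cell $V_{2n}$ has the law of $M$, and hence $\Pi(\mathcal B)\ge\eta/4$.

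Under $\Pi_0$, the element $z^{-1}wz$ has law $\nu^{*n}$ and is independent of $y_0$. For fixed $y_0$, the event $\mathcal B$ places it in a set $A$ with $\vol(A^{(r)})\ll\vol(Z_1^{(r)})$. Since $\UU$ contains a low point, the map $\UU^{(1)}\to X$ is at most $O(N^2)$-to-one. Thus $\vol(Z_1^{(r)})\ll N^2r^\eta$. Corollary \ref{cor:flat} gives
$$\Pi_0(\mathcal B)\ll r^{-\eta/8}Nr^{\eta/2}\le r^{\eta/4},$$
as $s\geq8/\eta$. It follows that
$$\mathrm D(\Pi\,\|\,\Pi_0)\ge\Pi(\mathcal B)\log\frac1{\Pi_0(\mathcal B)}-\log2\ge\frac{\eta^2T}{16}-O(1).$$
This contradicts \eqref{eq:kl} for large $N$.
\end{proof}

\section{Equidistribution}\label{sec:equi}
Let $\CC:t\mapsto\Gamma ga_t$ be either a closed geodesic or a geodesic running from cusp to cusp. In the first case $t$ ranges over a common period of $\CC$ and its neighbours, and in the second over $\R$. Let $W(Y)$ be the measure of the set of $t$ with $\hgt(ga_t)\le Y$. We write $\E_e$ for the average over $e\in\prod_iE_i$.

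\begin{thm}\label{thm:main}
Let $\delta,\eps\in(0,1)$ and $\phi\in C_c(X)$. The following holds for all sufficiently large $k$ and all $N$ sufficiently large in terms of $k$, uniformly in $\CC$. If $E_1,\dots,E_k$ are $(\delta,N)$-admissible at every $ga_t$, then
$$|\E_e\,\mu_{\CC_e}(\phi)-W\mu_X(\phi)|\le\eps W,\qquad\text{where }W=\E_e\,W(n(e)).$$
\end{thm}
Applied with $\delta/2$ in place of $\delta$, this contains Theorem \ref{thm:intro}.

\subsection{Time spent in the cusp}
\begin{lemma}\label{lem:cusp}
For $Y>1$ and $\Delta\ge0$ we have $W(Ye^\Delta)\le\big(1+\frac{\Delta+1}{\log Y}\big)W(Y)$.
\end{lemma}
\begin{proof}
We may assume that $B$ is split. The part of $\CC$ above height $1$ splits into arcs on which the height $y$ is monotone, with $|dt|=(1-y^2/R^2)^{-1/2}\,|dy|/y$ and $1<y<R\le\infty$. An arc with $R>Y$ spends time at least $\log Y$ below height $Y$. Between heights $Y$ and $Ye^\Delta$ it spends time at most $\operatorname{arccosh}(e^\Delta)\le\Delta+1$.
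\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to obtain the error $O(\eps W)$. Approximating from above and below, we may assume that $\phi$ is Lipschitz with values in $[-1,1]$. Take $c$ from Lemma \ref{lem:ld}, put $\eta=\min(c,\eps)$, and take $k_0$ from Proposition \ref{prop:dim}. Let $k\ge10k_0/\eps$.

Let $e^\sharp=(e_i)_{i>k_0}$, so that $N^{k/2}\le n(e^\sharp)\le N^{2k}$. Give the pairs $(t,e^\sharp)$ the product $\omega$ of Lebesgue measure and the uniform probability measure. Put
$$\Omega=\{\hgt(ga_t)\le n(e^\sharp)\},\qquad\Omega^+=\{\hgt(ga_t)\le n(e^\sharp)N^{4k_0}\}.$$
Lemma \ref{lem:cusp} gives $\omega(\Omega)\le W\le\omega(\Omega^+)\le(1+\eps)\omega(\Omega)$.

Let $\Omega^-\subset\Omega$ be the subset where $\alpha_{e^\sharp}ga_t$ is low. For fixed $t$, adjoin the coordinates of $e^\sharp$ one at a time. The exceptional case of Lemma \ref{lem:hecke}(ii) occurs at some stage with probability at most $kN^{-\delta}$. If it never occurs, the final height is at most $\max(\hgt(ga_t)/n(e^\sharp),2N^2)$. By Lemma \ref{lem:cusp} again,
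$$\omega(\Omega\setminus\Omega^-)\le kN^{-\delta}W(N^{2k})\le5kN^{-\delta}W(N^{k/2})\le\eps\,\omega(\Omega).$$
Thus $\Omega^-$ and $\Omega^+$ both have measure $(1+O(\eps))W$.

Apply Proposition \ref{prop:dim} to $(ga_t,e^\sharp)$, with $(t,e^\sharp)$ distributed according to $\omega$ normalized on $\Omega^-$. It gives a scale $r=e^{-T}$ with $\log N\le T\le k_0\log N$. Let $Z=\{|A_T\phi-\mu_X(\phi)|>2\eps\}$. Two points at distance at most $r$ are at distance $O(e^{t-T})$ after flowing for time $t\in[0,T]$, so their values of $A_T\phi$ differ by $O(1/T)$. Lemma \ref{lem:ld} therefore gives $\mu_X(Z^{(r)})\le r^\eta$. Averaging over the first $k_0$ coordinates, we get
$$\int_{\Omega^-}\E_{e_1,\dots,e_{k_0}}A_T\phi(\Gamma\alpha_ega_t)\,d\omega=(\mu_X(\phi)+O(\eps))\,\omega(\Omega^-).$$

Outside $\Omega^+$ the integrand vanishes. Indeed, every point involved there has height at least $\hgt(ga_t)/(n(e)e^T)\ge N$, and so lies outside the support of $\phi$. The set $\Omega^+\setminus\Omega^-$ contributes $O(\eps W)$. Finally, the integral over all $(t,e^\sharp)$ equals $\E_e\,\mu_{\CC_e}(\phi)$, because each $\mu_{\CC_e}$ is invariant under the flow.
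\end{proof}

\section{Applications}
The estimate of Theorem \ref{thm:main} is preserved under positive linear combinations. So a sequence of measures equidistributes in ratio if, for each fixed $k$, its terms are eventually positive combinations of measures $\E_e\,\mu_{\CC_e}$ as in the theorem, with $\delta$ fixed and $N\to\infty$.

A closed geodesic $\CC$ of discriminant $D$ comes from an optimal embedding $\iota:\OO_D\to\OO$ of the quadratic order, with $g^{-1}\iota(\OO_D)g$ diagonal. An invertible ideal $\mathfrak a$ sends it to $\mathfrak a\CC:t\mapsto\Gamma\alpha ga_t$, where $\OO\alpha=\OO\iota(\mathfrak a)$ and $\nrd\alpha>0$. This is the action of $\Cl^+(D)$.

\subsection{Changing the conductor}
Let $\epsilon_d>1$ be the fundamental unit of norm one in $\OO_d$, and put $G_f=(\OO_d/f)^\times/(\Z/f)^\times$. Then $G_f=\prod_{p^b\|f}G_{p^b}$, where $G_{p^b}$ has order $p^{b-1}(p-(\frac dp))$ and $G_p$ is cyclic. The natural map $G_f\to\Cl^+(df^2)$ has kernel $\langle\epsilon_d\rangle$ and cokernel $\Cl^+(d)$. A geodesic of discriminant $df^2$ has length $2|\langle\epsilon_d\rangle|\log\epsilon_d$. So the preimage $\tilde H\le G_f$ of a subgroup $H\le\Cl^+(df^2)$ satisfies
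\begin{equation}\label{eq:size}|\tilde H|\gg_d|H||\CC|.\end{equation}

\begin{lemma}\label{lem:conductor}
Let $Q$ be a product of distinct primes $p\,\|\,f$, each unramified in $B$ and coprime to $2d$. Then $\mu_{H\CC}$ is a positive combination of measures $\E_e\,\mu_{\CC'_e}$, where $\CC'$ has discriminant $d(f/Q)^2$ and $e$ runs over a product of sets $E_p\subset\mathbf P^1(\F_p)$, $p\mid Q$, with $|E_p|=|\tilde H\cap G_p|$.
\end{lemma}
\begin{proof}
For $p\mid Q$, the element $\iota(f\sqrt d)$ is non-zero and nilpotent modulo $p$. The computation in Lemma \ref{lem:hecke}(i) shows that the neighbour in the direction of its kernel has conductor $f/p$. So $\CC=\CC'_e$ for some $\CC'$ of conductor $f/Q$, and no direction $e_p$ is an eigenline for the embedding of $\CC'$.

The group $G_p$ acts simply transitively on the lines that are not eigenlines. Given $h\in G_Q$, choose a totally positive $\lambda\in\OO_d$ congruent to $h$ modulo $Q$ and to $1$ modulo $f/Q$. Comparing left ideals prime by prime shows that $\lambda\OO_d\cap\OO_{df^2}$ sends $\CC'_e$ to $\CC'_{he}$, up to a shift of time. Thus the orbit of $\CC$ under $\prod_{p\mid Q}(\tilde H\cap G_p)$ has the required form. The same holds for every member of $H\CC$, and we average over these members.
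\end{proof}

\subsection{Individual geodesics}
The counting in the next lemma is of the kind used in \cite{KR}.

\begin{lemma}\label{lem:typical}
Fix $k$. For all but $o(x)$ integers $f\le x$ there are $N\ge\exp(\sqrt{\log x})$ and $k$ primes $p\in[N,N^2]$ such that $p\,\|\,f$ and $|\langle\epsilon_d\rangle\cap G_p|\ge p^{1/4}$ in $G_f$.
\end{lemma}
\begin{proof}
Fix $R\geq1$ and put $N_j=\exp(2^j\sqrt{\log x})$ for $0\le j\le R$. The sum of $1/p$ over $(N_j,N_{j+1}]$ tends to $\log2$, and $N_R=x^{o(1)}$. By the method of moments, the numbers of prime factors of $f$ in these $R$ intervals converge to independent Poisson variables of mean $\log2$. So the limiting proportion of $f$ having fewer than $k$ prime factors in every interval tends to $0$ as $R\to\infty$.

Write $f=pf_0$ with $p\in(N_0,N_R]$. Put $y=(\log x)^3$ and $\Lambda_0=\lcm_{\ell^b\|f_0}|G_{\ell^b}|$. Let $w(p)$ be the least common multiple of the prime powers up to $y$ that divide $|G_p|$. We claim that only $o(x)$ pairs $(p,f_0)$ with $pf_0\le x$ violate one of the following conditions:
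\begin{enumerate}[(a)]
\item $p\nmid f_0$;
\item $\epsilon_d$ has order at least $p^{1/3}$ in $G_p$;
\item $w(p)\le p^{1/12}$;
\item no prime power exceeding $y$ divides both $|G_p|$ and $\Lambda_0$.
\end{enumerate}
Under these conditions $\epsilon_d^{\Lambda_0}$ lies in the factor $G_p$ and has order at least $p^{1/3}/w(p)\ge p^{1/4}$. So the claim implies the lemma.

The claim is clear for (a). A prime $p\le P$ violating (b) divides $\prod_{j\le P^{1/3}}(\epsilon_d^j-\epsilon_d^{-j})/\sqrt d$. There are therefore $O(P^{2/3})$ such primes, and those exceeding $N_0$ have reciprocal sum $o(1)$. For (c), the Brun--Titchmarsh inequality gives
$$\sum_{N_0<p\le N_R}\frac{\log w(p)}p\ll_R\sum_{\ell^a\le y}\frac{\log\ell}{\varphi(\ell^a)}\ll\log y=o(\log N_0),$$
so the exceptions again have reciprocal sum $o(1)$. For (d), if $\ell^a\mid\Lambda_0$, then $f_0$ is divisible by $\ell^a$ or by a prime $\equiv\pm1\bmod\ell^a$. This happens for a proportion $O(\ell^{-a}\log x)$ of the $f_0\le x/p$. Only $O(\log x)$ prime powers divide $|G_p|$, so (d) fails for a proportion $O(1/\log x)$.
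\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:single}]
Combine Lemma \ref{lem:typical}, Lemma \ref{lem:conductor} with $H$ trivial, and Theorem \ref{thm:main} with $\delta=1/5$. For given $\phi,\psi$ and $\eps$, we find that for almost all $f$ every $\CC_f$ has $\mu_{\CC_f}(\phi)/\mu_{\CC_f}(\psi)$ within $\eps$ of $\mu_X(\phi)/\mu_X(\psi)$. A diagonal argument over a countable dense family of test functions produces $\mathcal N$.

For continued fractions we use the classical cross-section $\Sigma$ to the flow on the modular surface \cite{Ar}. It consists of the classes of
$$\begin{pmatrix}1&z\\-x&1-xz\end{pmatrix},\quad\begin{pmatrix}x&1-xz\\-1&z\end{pmatrix},\qquad0<x<1,\quad0<z<\frac1{1+x}.$$
The return map acts on $x$ as the Gauss map, and the transverse measure of $\mu_X$ is proportional to $dx\,dz$. The geodesic attached to $x_f$ meets $\Sigma$ in points whose $x$-coordinates run once or twice through the periodic part of the Gauss orbit of $x_f$.

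For an interval $I\subset(0,1)$, let $\phi_I(y)$ be the number of $t\in[0,1)$ such that $ya_{-t}$ is a point of $\Sigma$ with $x\in I$. Since $\Sigma$ is relatively compact, $\phi_I$ has compact support. It is bounded and continuous off a null set, so ratio convergence extends to it by approximation from above and below. Now $\mu_{\CC_f}(\phi_I)$ counts the crossings with $x\in I$, while $\mu_X(\phi_I)$ is proportional to $\int_Idx/(1+x)$. Take $I$ to be the cylinder of the given word, and divide by the case $I=(0,1)$.
\end{proof}

\subsection{Smooth conductors and $q$-orbits}
\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Put $H_p=\tilde H\cap G_p$. For each prime $\ell$, choose a factor $G_p$ whose Sylow $\ell$-subgroup is as large as possible. The product $G'$ of these Sylow subgroups is cyclic of order $\Lambda_d(f)$, and $\tilde H\cap G'\subset\prod_pH_p$. By \eqref{eq:size},
$$\prod_{p\mid f}|H_p|\ge|\tilde H|\Lambda_d(f)/|G_f|\ge f^{\delta-o(1)}.$$
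Let $\delta'=\delta/3$ if $\delta\le1/2$, and $\delta'=(\delta-\frac12)/3$ otherwise. Call $p\mid f$ \emph{good} if $p\ge\sqrt{\log f}$ and $|H_p|\ge2p^{\delta'}$. The good primes have product at least $f^{\delta-\delta'-o(1)}$.

Fix $k$. Let $P$ be the largest prime factor of $f$, and consider the intervals $(P^{2^{-j-1}},P^{2^{-j}}]$, $j\ge0$. Those containing fewer than $k$ good primes contribute at most $P^{2k}=f^{o(1)}$ to this product. So there is a highest interval $(N,N^2]$ containing $k$ good primes $p_1,\dots,p_k$, and $N\to\infty$. Lemma \ref{lem:conductor} with $Q=p_1\cdots p_k$ now gives equidistribution in ratio.

Suppose that $\delta>1/2$, and let $0<\eps<\delta'$. The other good primes up to $N^2$ have product $f_1\ge f^{1/2+\delta'}$. Apply Lemma \ref{lem:conductor} with $Qf_1$. The geodesics $\CC'$ have height $O(f/f_1)$ throughout, and this is at most $f_1^{1-\eps}$.

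Starting from a point of height at most $f_1^{1-\eps}$, adjoin the random neighbours at the primes $p\mid f_1$ one by one. Each step is exceptional in Lemma \ref{lem:hecke}(ii) with conditional probability at most $\pi_0=(\log f)^{-\delta'/2}$. Couple the steps to independent signs $\sigma_p$ with $\Prob(\sigma_p=1)=\pi_0$, so that $\sigma_p=1$ at every exceptional step. The logarithm of the final height is then at most
$$\max\Big((1-\eps)\log f_1+\sum_{p\mid f_1}\sigma_p\log p,\ \ \log(2N^2)+\max_{j\geq0}S_j\Big),$$
where $S_j$ is the sum of $\sigma_p\log p$ over the last $j$ steps. The first entry is negative with probability $1-o(1)$. Since $p\le N^2$ and $\pi_0<1/10$, the sequence $\exp(S_j/\log N)$ is a supermartingale. Hence $\max_jS_j\le(k-3)\log N$ outside an event of probability $e^{3-k}$.

So the final height is at most $N^k\le Q$ with probability at least $1-e^{3-k}-o(1)$. For large $k$, the weights $W$ in Theorem \ref{thm:main} therefore add up to at least $1-\eps$ times the total length. It follows that $\liminf\mu_{H\CC}(\psi)/\mu_{H\CC}(X)\ge\mu_X(\psi)$ for all non-negative $\psi\in C_c(X)$. For probability measures this implies weak convergence.
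\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:q}]
Let $\mathcal L_{a/q}$ be the vertical geodesic over $a/q$. We claim that, for the appropriate common choice of orientation,
\begin{equation}\label{eq:vertical}\mu_{\CC_a}(\phi)=\mu_{\mathcal L_{a/q}}(\phi)+O_\phi(1)\end{equation}
for Lipschitz $\phi$ of compact support (compare \cite{No}). Let $\lambda>1$ satisfy $\lambda+\lambda^{-1}=a+\bar a$, so that $\max(a,\bar a)\le\lambda\le2q$. The axis of the matrix has endpoints $(a-\lambda^{\pm1})/q$. The points $(a+iy)/q$ with $\lambda^{-1}\le y\le\lambda$ follow the axis within distance $O(y/\lambda+1/(\lambda y))$ for one period $2\log\lambda$. The ray $y>\lambda$ stays within bounded distance of the imaginary axis, so it contributes $O_\phi(1)$. The same holds for the ray $y<\lambda^{-1}$ after applying the inverse matrix. This proves \eqref{eq:vertical}. The error is negligible, since $W\ge k\log N$ in Theorem \ref{thm:main}. Reversing all orientations preserves $\mu_X$, so the choice of orientation is immaterial.

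Let $q=Qq_0$ and $a=a_0+q_0b$. Then $\mathcal L_{a/q}$ is the neighbour of $\mathcal L_{a_0/q_0}$ given by $\begin{psmallmatrix}1&b\\0&Q\end{psmallmatrix}$, whose direction at $p\mid Q$ is $(-b:1)$. Put $H_p=H\cap(\Z/p)^\times$. As $a$ runs over a coset of $\prod_{p\mid Q}H_p$, the directions run over a product of sets of sizes $|H_p|$. This replaces Lemma \ref{lem:conductor}, and the previous proof gives equidistribution in ratio.

For $\delta>1/2$, take $q_0=q/(Qf_1)$ in the notation of that proof. The geodesic $\mathcal L_{a_0/q_0}$ has height at most $f_1^{1-\eps}$ on a segment of length $2\log q_0+2(1-\eps)\log f_1\ge(2-3\eps)\log q$. Since $|\CC_a|\le2\log(2q)$, the previous argument applied to this segment excludes escape of mass.
\end{proof}

\subsection{Arbitrary discriminants}
\begin{proof}[Proof of Corollary \ref{cor:local}]
We may fix a large $k$, absorbing the ideals from the remaining sets into $\CC$. Put $N_1=N^m$ and $E_i=\{\OO\iota(\pp^m):\pp\in\PP_i\}$. It suffices to show that these sets are $(\delta/(3m),N_1)$-admissible at every $ga_t$.

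Their directions are eigenlines of $\beta_0=\iota(\sqrt D)$, and $\|\beta_0\|_{ga_t}=\sqrt{2D}$. Let $\beta\in\VV$ satisfy $\|\beta\|_{ga_t}\le N_1^{10k}=D^{o(1)}$. Since $\iota$ is optimal, $\beta$ is not proportional to $\beta_0$. So $[\beta,\beta_0]$ is a non-zero element anticommuting with $\beta_0$. By the Skolem--Noether theorem, the elements anticommuting with $\beta_0$ form a line over the field $\Q(\beta_0)$ spanned by an invertible element. Hence $\nrd[\beta,\beta_0]$ is a non-zero integer, and it is $O(D^2)$.

If $\OO\iota(\pp^m)$ is special for $\beta$, then $\beta$ and $\beta_0$ have a common eigenline modulo the prime below $\pp$. That prime then divides $\nrd[\beta,\beta_0]$. So $E_i$ has $O(\log D)=O(|E_i|^{1/2})$ special elements, which is a proportion $O(N^{-\delta/2})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
Take $N=(\log D)^A$ with $A\geq4$ large in terms of $\theta_0$. By the explicit formula there are at least $N$ split primes in $[N,N^2]$. They provide sets $\PP_i$ as in Corollary \ref{cor:local}, with $\delta=1/2$ and $k\to\infty$. An orbit $\Cc$ of $\Cl^+(D)^m$ is invariant under every $\pp^m$, so these orbits equidistribute in ratio.

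It remains to exclude escape of mass. The measure $\mu_\Cc$ is stationary for the step given by a random element of $E_1$. Consider $F=\log\max(\hgt,2N_1^2)$. By Lemma \ref{lem:hecke}(ii), a non-exceptional step does not increase $F$, and it lowers $F$ by at least $\log N_1$ when $\hgt>2N_1^3$. An exceptional step has probability $o(1)$ and raises $F$ by at most $2\log N_1$. The mean change of $F$ is zero, so only a proportion $o(1)$ of $\mu_\Cc$ lies above height $2N_1^3$. The weights $W$ in Theorem \ref{thm:main} therefore add up to $(1-o(1))\mu_\Cc(X)$.
\end{proof}

\end{document}
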